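\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\title[Hopf invariants of Greek letter elements]{Stable Hopf invariants and spheres of origin of Greek letter elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\tv}{\tilde v}
\newcommand{\tQ}{\tilde Q}

\begin{document}

\begin{abstract}
We will compute the monochromatic stable Hopf invariant of the Greek letter elements at every height, and then pass to the actual homotopy groups of spheres. At every prime, if the exponents are sufficiently divisible, the Greek letter element with denominator $p^{i_0}v_1^{i_1}\cdots v_{n-1}^{i_{n-1}}$ desuspends to $S^{2m+1}$, where $m=\sum p^hi_h$. For such exponents, $\beta_{k/j,i}$ is born exactly on $S^{2(pj+i)+1}$ and has stable Hopf invariant $\beta_{k-j/i}$.
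\end{abstract}

\maketitle

\section{Introduction}

We will study the place of the periodic families in the EHP sequence. The problem is to find, for each element, the sphere on which it is born and its Hopf invariant.

At chromatic height one the answer is classical, by the work of Gray \cite{gr69}, Mahowald \cite{ma82} and Thompson \cite{th90}. For example, at an odd prime $\alpha_{k/i}$ is born on $S^{2i+1}$. At height two, computations of Bendersky \cite{ben86} and others suggested that the Hopf invariant of $\beta_{k/j,i}$ is $\beta_{k-j/i}$. Wang \cite{wang} found a formula for the Bousfield-Kuhn functor of the James-Hopf map in Morava $E$-theory; see Behrens and Rezk \cite{br} for a dual description. From it he deduced the suggested answer in the second monochromatic layer for $p\geq5$. This leaves open whether $\beta_{k/j,i}$ desuspends as far as expected, and whether its actual stable Hopf invariant might instead be an element of greater height on a higher cell. Both questions are answered in \cite{wang} for $i=j=1$, in agreement with \cite{ben86}.

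This paper goes further in two directions. First, we will extend the monochromatic computation to all heights. Second, for sufficiently divisible exponents we will remove both the localization and the restriction on the prime. We will show that the Greek letter elements do desuspend to the predicted sphere, and that the predicted formula for the James-Hopf map holds in the actual homotopy groups.

\subsection{Backgrounds and notations}

\subsubsection{Morava $E$-theory and the $p$-series}

Everything is localized at a prime $p$, and $q=2p-2$. We fix a height $n\geq2$. We write $E$ for Morava $E$-theory of height $n$, $\G$ for the extended stabilizer group, and $M_n$ for the $n^{th}$ monochromatic layer. Set $M=E_*/(p^\infty,\dots,v_{n-1}^\infty)$. If $E^*W$ is free of finite rank, then $E_*M_nW=\Sigma^{-n}\mathrm{Hom}_{E_*}(E^*W,M)$.

We use the Araki generators, with $v_0=p$. Put $x=\xi^{p-1}$ and $c_h=(p-1)p^h$. The series $[p](\xi)$ is the formal sum of the terms $v_l\xi^{p^l}$. So it equals $\sum_lv_l\xi^{p^l}U_l$ for some $U_l\in BP_*[[x]]$ with constant term $1$. Define $Q_h=\sum_{l\geq h}v_l\xi^{p^l-p^h}U_l$. Then
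\begin{equation}\label{rec}
Q_0=[p](\xi)/\xi,\qquad Q_h=v_hU_h+x^{p^h}Q_{h+1},
\end{equation}
and $x^{p^h}=\xi^{c_h}$. Over $E_*$, the series $Q_n$ is a unit.

\subsubsection{Greek letter elements}\label{greek}

For a sequence $I=(i_0,\dots,i_{n-1})$ of positive integers, we write
$$v^I=p^{i_0}v_1^{i_1}\cdots v_{n-1}^{i_{n-1}},\qquad I'=(1,i_0,\dots,i_{n-2}),\qquad m(I)=\sum_{h=0}^{n-1}p^hi_h.$$
Let $J_h=(p^{i_0},\dots,v_{h-1}^{i_{h-1}})$. We call $I$ \emph{invariant} if $v_h^{i_h}$ is primitive in $BP_*/J_h$ for each $h<n$.

A \emph{Moore spectrum of type $I$} is a spectrum $V=V_n$, where $V_0=\Sph$ and $V_{h+1}$ is the fiber of a self map $V_h\to\Sigma^{-i_h|v_h|}V_h$ which induces $\pm v_h^{i_h}$ on $BP$-homology. So $BP_*V$ is a shift of $BP_*/J_n$. We denote the projection to the top cell by $\pi:V\to\Sph$.

\begin{defi}
A Greek letter element $\alpha^{(n)}_{k/I}$ is the image under $\pi$ of an element of $\pi_*V$ with $BP$-Hurewicz image $v_n^k$, for some Moore spectrum $V$ of type $I$.
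\end{defi}

These realize the algebraic Greek letter elements of \cite{mrw}. For $I=(i,j)$ the usual name is $\beta_{k/j,i}$, and $i$ is omitted when it is $1$.

By Hopkins and Smith \cite{hs}, a finite spectrum of type at least $h\geq1$ has a $v_h$-self map, any two have a common iterate, and every map between such spectra commutes with suitable iterates. So for sufficiently divisible $t$ there is a well defined self map $v_h^t$, of degree $t|v_h|$. The \emph{standard} element $\alpha^{(n)}_{k/I}$ is obtained by building $V$ from these maps and restricting $\pi v_n^k$ to the bottom cell.

\subsubsection{The Bousfield-Kuhn functor}\label{bk}

Let $L_T$ be localization with respect to the telescope $T(n)$. For a finite spectrum $V$ of type at least $n$, we have $[V,L_TW]_*=v_n^{-1}[V,W]_*$. The Bousfield-Kuhn functor $\Phi$ goes from pointed spaces to $T(n)$-local spectra. It preserves fiber sequences, and $\Phi\Omega^\infty=L_T$. If $A$ is a finite pointed complex with a $v_n$-self map, there is a natural isomorphism
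$$v_n^{-1}\pi_*(X;A)\cong[\Sigma^\infty A,\Phi X]_*,$$
which is the previous one when $X=\Omega^\infty W$. See \cite{kuhn08}.

\subsubsection{Stable Hopf invariants}\label{hopf}

The spectrum $P=\Sigma^\infty B\Sigma_p$ has cells in dimensions $mq-1$ and $mq$ for $m\geq1$. We set
$$P_m=P/P^{(mq)},\qquad \bar P_m=P/P^{(mq-1)},\qquad P_l^m=P^{(mq)}/P^{(lq)}.$$
The James-Hopf map is a map $jh:\Omega^\infty\Sph\to\Omega^\infty P$. Its composite with the map to $\Omega^\infty\bar P_m$ is null on $\Omega^{2m}S^{2m}$, see \cite{kuhn82}.

We say that $\alpha\in\pi_*\Sph$ has \emph{stable Hopf invariant $\gamma$ on the $mq$-cell} if the image of $jh_*\alpha$ in $\pi_*\bar P_m$ is nonzero and comes from $\gamma$ on the bottom cell. In this case $\alpha$ does not desuspend to $S^{2m}$. Let $\theta=\Phi(jh):L_T\Sph\to L_TP$. It induces a map $M_n\Sph\to M_nP$, and the same definition gives the \emph{monochromatic} stable Hopf invariant.

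Recall that
$$E^*P_m=x^{m+1}E^*[[x]]/(x^{m+1}Q_0),\qquad E^*\bar P_m=x^mE^*[[x]]/(x^{m+1}Q_0).$$
We will use Theorem 1.1 of \cite{wang}, which holds at all primes and heights. It says that there is a unit $\epsilon$ such that
\begin{equation}\label{trace}
\theta^*f=\frac{\epsilon}{p}\,\mathrm{tr}(f)\qquad\text{for }f\in E^*P,
\end{equation}
where $\mathrm{tr}$ is the trace of the finite extension $E^*\to E^*[[x]]/Q_0$. Both $\theta^*$ and the trace commute with $\G$, so $\epsilon$ is a unit of $E_0^{\G}=\Z_p$.

\subsubsection{Other conventions}\label{conv}

A statement holds for \emph{sufficiently divisible} $t$ if it holds for all positive multiples of some positive integer. When this is said of a list of numbers, the integer for each entry may depend on the earlier entries.

Let $\T$ be the circle group and $\lambda$ its standard character. All $\T$-spectra are Borel $\T$-spectra, and ordinary spectra are given the trivial action. We write $X^u$ for the underlying spectrum of $X$. We denote the Euler class by $a:S^0\to S^\lambda$. The cofiber sequence $S(N\lambda)_+\to S^0\to S^{N\lambda}$ shows that a map out of $X$ is divisible by $a^N$ exactly when it is null on $S(N\lambda)_+\wedge X$. The $p^{th}$ power map $S^\lambda\to S^{\lambda^p}$ induces multiplication by $Q_0$ in Borel $BP$-cohomology, and will also be called $Q_0$.

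Self maps are allowed to have a degree, and we often omit the corresponding suspensions. These degrees are always even, in the sense that the symmetry on the smash square of the corresponding sphere is the identity.

\subsection{Statement of the main results}

We begin with the homological Hopf invariant. In the following, $m=m(I)$, and Hopf invariants are given up to a factor in $\Z_p^\times$.

\begin{thm}\label{homol}
Let $p$ be any prime, $I$ an invariant sequence, and $\omega$ a homogeneous unit of $E_*$. Let $\mu=\omega/v^I\in E_*M_n\Sph$. Then $\theta_*\mu$ maps to zero in $E_*M_nP_m$. Its image in $E_*M_n\bar P_m$ is nonzero, and is the class
$$\mu'=\frac{\omega\,v_n^{-i_{n-1}}}{p\,v_1^{i_0}v_2^{i_1}\cdots v_{n-1}^{i_{n-2}}}$$
on the bottom cell.
\end{thm}

\begin{thm}\label{mono}
Suppose in addition that $2p-2>n^2$ and that $\mu$ is fixed by $\G$. Then $\mu$ and $\mu'$ are the Hurewicz images of unique elements of $\pi_*M_n\Sph$, and the monochromatic stable Hopf invariant of $\mu$ is $\mu'$ on the $mq$-cell.
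\end{thm}

For $n=2$ and $p$ odd, these are Theorems 1.2 and 1.3 of \cite{wang}. Our main results concern the actual homotopy groups.

\begin{thm}\label{main}
Let $p$ be any prime and $n\geq2$. Let $i_0$ be any positive integer, divisible by $4$ if $p=2$. Let $i_1,\dots,i_{n-1},k$ be sufficiently divisible, and let $\alpha\in\pi_*\Sph$ be the standard element $\alpha^{(n)}_{k/I}$.
\begin{enumerate}
\item[(a)] The image of $jh_*\alpha$ in $\pi_*\bar P_m$ is a Greek letter element $\alpha^{(n)}_{k-i_{n-1}/I'}$ on the bottom cell.
\item[(b)] The element $\alpha$ desuspends to $S^{2m+1}$.
\item[(c)] The map $\pi v_n^k:\Sigma^{k|v_n|}V\to\Sph$, of which $\alpha$ is the restriction, desuspends to $S^{2m+1}$ and does not desuspend to $S^{2m}$.
\end{enumerate}
\end{thm}

In (c) we regard the source as a finite complex in the stable range. To desuspend to $S^r$ means to lift from $\Omega^\infty\Sph$ to $\Omega^rS^r$. At height two we also get the lower bound for the element itself.

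\begin{thm}\label{beta}
Let $p$ be any prime and $i$ any positive integer, divisible by $4$ if $p=2$. For sufficiently divisible $j,k$, the standard element $\beta_{k/j,i}\in\pi_*\Sph$ is born exactly on $S^{2(pj+i)+1}$. Its stable Hopf invariant is an element $\beta_{k-j/i}$ on the cell of dimension $(pj+i)q$.
\end{thm}

\begin{rem}
The proofs give no explicit bound for the divisibility which is needed. For $n\geq3$, we do not prove that the class in Theorem \ref{main}(a) is nonzero in $\pi_*\bar P_m$, nor that $\alpha$ is nonzero. Whenever that class is nonzero, it gives the stable Hopf invariant, and $\alpha$ is born exactly on $S^{2m+1}$.
\end{rem}

\subsection{Outline of the proof}

By (\ref{rec}), modulo $Q_h$ the element $v_h$ is $x^{p^h}Q_{h+1}$ times a unit, and $Q_{h+1}$ begins with $v_{h+1}$. So each factor $v_h$ in a denominator can be traded for a factor $v_{h+1}$, at the cost of $p^h$ Moore cells. Once the trace in (\ref{trace}) is written as a residue, this gives Theorem \ref{homol}. Theorem \ref{mono} follows by sparseness, as in \cite{wang}.

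For Theorem \ref{main} we will realize the trade by maps of $\T$-spectra. On suitable $\T$-spectra we will factor $v_h^t$ as $a^{c_ht}w^t$, where the underlying map of $w^t$ is a $v_{h+1}$-self map. Following the plan of Hopkins and Smith \cite{hs}, we construct one example by a vanishing line and then use a thick subcategory argument. Taking homotopy orbits, we find that the obstruction in $P$ to desuspending to $S^{2m+1}$ vanishes after inverting $v_n$. The remaining obstructions lie in the higher layers of the Goodwillie tower. They are killed by a number of suspensions which does not depend on $i_{n-1}$, and we will use a connectivity argument to absorb these suspensions.

The idea of compressing the maps $v_h$, as a higher form of the Cohen-Moore-Neisendorfer theorem, goes back to the program of Gray \cite{gr93}. The shift from $v_h$ to $v_{h+1}$ is the one predicted for the root invariant by Mahowald and Ravenel \cite{mr93}. Behrens and Carlisle \cite{bc} relate this shift to equivariant self maps, and Burklund, Hausmann, Levy and Meier \cite{bhlm} have proved a periodicity theorem for finite groups. Our Theorem \ref{div} is of the same kind, and we claim no priority for the existence of equivariant periodic self maps. We give a separate proof because we need the circle group and the exact relation with the Euler class.

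\subsection{Organization of the paper}

Theorem \ref{homol} is proved in Section \ref{sh}, and Theorem \ref{mono} in Section \ref{sm}.

Section \ref{sp} collects formal facts on self maps. In Section \ref{se} we will construct the equivariant example, and in Section \ref{sd} we will deduce the general factorization of $v_h^t$.

In Section \ref{sa} we will apply this to the James-Hopf map and prove Theorem \ref{main}(a). The rest of Theorem \ref{main} is proved in Section \ref{so}, and Theorem \ref{beta} in Section \ref{sb}.

\section{The homological Hopf invariant at arbitrary height}\label{sh}

Let $t_l=\frac1p\mathrm{tr}(x^l)$ for $l\geq1$. By (\ref{trace}), we have to compute the products $t_l\mu$. We will first express $t_l$ as a residue. The same residue form appears in Strickland's description of $K(n)$-local duality \cite{str00}.

The series $Q_0$ is invertible in the completion of $E_*((x))$ at $(p,\dots,v_{n-1})$. Let $\mathrm{res}$ denote the coefficient of $x^{-1}$ in that ring. Let $\ell$ be the logarithm of the formal group. Then $\ell'(\xi)$ is an integral power series in $x$ with constant term $1$.

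\begin{lem}\label{res}
We have $t_l=\frac{1}{p-1}\,\mathrm{res}\big(x^{l-1}\ell'(\xi)/Q_0\big)$.
\end{lem}
\begin{proof}
We have $\mathrm{tr}(f)=\mathrm{res}(fQ_0'/Q_0)$, with the derivative taken in $x$. This is standard for the Weierstrass polynomial of $Q_0$, and the unit factor contributes no residue. Differentiating $\ell([p](\xi))=p\ell(\xi)$ gives
$$\ell'([p](\xi))\,\big(Q_0+(p-1)xQ_0'\big)=p\,\ell'(\xi).$$
Hence $(p-1)xQ_0'\equiv p\ell'(\xi)$ modulo $Q_0$, and the lemma follows.
\end{proof}

Next we need the numerical consequences of invariance. They are known, see \cite{tsu}, and we include the short proof.

\begin{lem}\label{num}
If $I$ is invariant, then $p^{i_0-1}$ divides $i_1$. Moreover $p^{i_0}$ divides $\binom{i_h}{r}$ for $2\leq h<n$ and $0<r<i_{h-1}$.
\end{lem}
\begin{proof}
Write $\eta_Rv_h=v_h+\gamma$, where $\gamma$ does not involve $v_h$. Comparing powers of $v_h$, we find $\binom{i_h}{r}\gamma^r=0$ in $BP_*BP/J_h$ for all $r\geq1$. This ring is free over $\Z/p^{i_0}$. For $h=1$, $\gamma$ is $pt_1$ times a unit, and we take $r=1$. For $h\geq2$ we have
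$$\gamma\equiv v_{h-1}t_1^{p^{h-1}}-v_{h-1}^pt_1\mod(p,\dots,v_{h-2}),$$
so $\gamma^r$ is not divisible by $p$ in $BP_*BP/J_h$ when $r<i_{h-1}$. (In this proof $t_1$ is the usual generator of $BP_*BP$.)
\end{proof}

\begin{lem}\label{trade}
For $0\leq h<n$, we have
$$(v_hU_h)^{i_h}\equiv(-x^{p^h}Q_{h+1})^{i_h}\mod(Q_0,Q_1^{i_0},\dots,Q_h^{i_{h-1}}).$$
\end{lem}
\begin{proof}
By (\ref{rec}), it suffices to show that $\binom{i_h}{r}Q_h^r$ lies in the ideal for $r\geq1$. This is clear for $h=0$. Modulo $Q_0$, the element $p$ is a multiple of $Q_1$. By Lemma \ref{num}, the $p$-adic valuation of $\binom{i_1}{r}$ is at least $i_0-1-\mathrm{ord}_p(r)\geq i_0-r$. This settles $h=1$. For $h\geq2$ the ideal contains $p^{i_0}$, and we apply Lemma \ref{num} again.
\end{proof}

Now we compute in the top local cohomology module of $E_*[[x]]$, which is $M\otimes_{E_*}E_*((x))/E_*[[x]]$. Its elements can be written as generalized fractions $[f/(y_0,\dots,y_n)]$, where the $y_j$ form a system of parameters. We will use the following cases of the transformation law. Permuting the $y_j$ changes only the sign. One $y_j$ may be changed by an element of the ideal generated by the others. A common factor of $f$ and one $y_j$ may be cancelled.

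For $0\leq h<n$, let
$$\Gamma_h=\big[\,1\,/\,(Q_0,Q_1^{i_0},\dots,Q_h^{i_{h-1}},v_h^{i_h},\dots,v_{n-1}^{i_{n-1}})\,\big].$$
The ideals generated by these denominators are proper, and they increase with $h$ by Lemma \ref{trade}. So all of them are systems of parameters. Modulo $J_n$ the series $Q_0$ divides a power of $x$. It follows that $\Gamma_0$ is, up to sign, the polar part of $\frac{1}{v^I}Q_0^{-1}$.

By Lemma \ref{trade},
$$x^{p^hi_h}\Gamma_h=(-U_h)^{i_h}\Gamma_{h+1}\qquad\text{for }h\leq n-2.$$
For $h=n-1$, the same lemma replaces the last denominator by $x^{p^{n-1}i_{n-1}}$ times a unit with constant term $\pm v_n^{i_{n-1}}$. We cancel all but one factor $x$, and then reduce everything else modulo $x$. The result is
$$x^{m-1}\Gamma_0=\pm\big[\,v_n^{-i_{n-1}}\,/\,(p,v_1^{i_0},\dots,v_{n-1}^{i_{n-2}},x)\,\big].$$
This element is killed by $x$ and by $p$. So Lemma \ref{res} gives
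$$t_m\mu=\pm\mu',\qquad t_l\mu=0\quad\text{for }l>m.$$

Hence $\theta_*\mu$ vanishes on $E^*P_m$, and on $E^*\bar P_m$ it is the functional $x^mf\mapsto\pm\epsilon f(0)\mu'$. Restriction to the bottom cell of $\bar P_m$ is the surjection $x^mf\mapsto f(0)$. So the inclusion of that cell is injective on $E_*M_n$, and takes $\pm\epsilon\mu'$ to this functional. This proves Theorem \ref{homol}.

\section{The monochromatic stable Hopf invariant at large primes}\label{sm}

We will show that for large primes the homological answer determines the homotopical one.

\begin{lem}
Let $q>n^2$, and let $W$ be $\Sph$ or $\bar P_m$. Then the Hurewicz map $\pi_tM_nW\to(E_tM_nW)^{\G}$ is an isomorphism for $t\equiv-n$ modulo $q$.
\end{lem}
\begin{proof}
We use the Adams-Novikov spectral sequence
$$H^s_c(\G;E_tM_nW)\Rightarrow\pi_{t-s}M_nW.$$
Since $p-1>n^2/2\geq n$, the stabilizer group has $p$-cohomological dimension $n^2$, and the $E_2$-term vanishes for $s>n^2$. The central subgroup $\F_p^\times$ acts on $E^{2j}W$ through the $j^{th}$ power of a faithful character. So the $E_2$-term also vanishes unless $t\equiv-n$ modulo $q$. As $q>n^2$, there are no differentials, and only $s=0$ contributes to the stems in question.
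\end{proof}

The class $\mu'$ is fixed by $\G$, because the inclusion of the bottom cell is injective on $E_*M_n$ and equivariant. So $\mu$ and $\mu'$ define homotopy classes. By the lemma, the identity of Theorem \ref{homol} holds in $\pi_*M_n\bar P_m$. This proves Theorem \ref{mono}.

\section{Self maps in thick subcategories}\label{sp}

We will use the arguments of \cite[Section 3]{hs} in several stable symmetric monoidal categories, so we state them abstractly. They rest on the following consequence of the binomial theorem.
\begin{itemize}
\item[($*$)] Let $f,g$ be commuting operators on an abelian group killed by a power of $p$. If $(f-g)^ry=0$ for some $r$, then $f^ty=g^ty$ for sufficiently divisible $t$.
\end{itemize}

\begin{defi}
Let $\mathcal A$ be a class of objects, each killed by a power of $p$. A \emph{periodicity} $w$ of degree $d$ on $\mathcal A$ gives each object a self map whose degree is a positive multiple of $d$. Its iterate of degree $td$ is written $w^t$. We require that each map, of any degree, between objects of $\mathcal A$ commutes with $w^t$ for sufficiently divisible $t$. A self map $f$ of degree $ed$ \emph{agrees} with $w$ if $f^t=w^{et}$ for sufficiently divisible $t$.
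\end{defi}

\begin{lem}\label{thick}
Let $w$ be a periodicity on $\mathcal A$.
\begin{enumerate}
\item[(a)] It extends to the thick subcategory generated by $\mathcal A$.
\item[(b)] Let $(f,f',f'')$ be an endomorphism of a cofiber sequence in this subcategory. If two of the maps agree with $w$, so does the third. Agreement also passes to retracts. In particular the extension is unique up to iteration, and the objects on which $w$ is nilpotent form a thick subcategory.
\item[(c)] The periodicity $w$ is nilpotent on the cofiber of $w^t$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) It suffices to adjoin one object at a time. An idempotent commutes with $w^t$ for suitable $t$, and this handles retracts.

Let $X\to X'\to X''$ be a cofiber sequence with $X,X'\in\mathcal A$. For suitable $t$ we can complete the maps $w^t$ to an endomorphism of the sequence, which defines $w^t$ on $X''$. Let $W\in\mathcal A$. Let $\delta_t$ be postcomposition with $w^t$ minus precomposition with $w^t$. It acts on the long exact sequence of maps out of $W$, and $\delta_t$ divides $\delta_{t'}$ when $t$ divides $t'$. Each map from $W$ to $X$ or $X'$ is killed by some $\delta_t$. By exactness, each map from $W$ to $X''$ is killed by some $\delta_t^2$, hence by some $\delta_{t'}$ in view of ($*$). The same argument applies to maps $X''\to W$, and after that to maps $X''\to X''$.

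(b) Suppose that $f,f'$ agree with $w$. After iteration, $\delta=f''^{\,t}-w^{et}$ is part of an endomorphism $(0,0,\delta)$ of the sequence. So $\delta^2=0$. We may assume that $f''$ commutes with $w^{et}$, and then ($*$) applies. The case of a retract is immediate.

(c) Apply (b) to the endomorphism $(w^t,w^t,0)$ of the sequence which defines the cofiber.
\end{proof}

\section{Construction of an equivariant example}\label{se}

The goal of this section is the following proposition. Nothing else from this section is used later.

\begin{prop}\label{example}
For each $h\geq1$ there are finite spectra $V$ of type $h$ and $Y$ of type $0$, positive integers $e,t$, and maps as follows.
\begin{enumerate}
\item[(a)] An equivariant self map $z$ of $V$ such that $a^{e(p^h-1)}z=Q_0^e$, and such that $v=z^u$ is a $v_h$-self map of degree $e|v_h|$.
\item[(b)] An equivariant self map $w$ of $Z=Y\wedge V\wedge V/z$ such that $a^{c_het}w=1\wedge v^t\wedge1$, and such that $w^u$ is a $v_{h+1}$-self map.
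\end{enumerate}
\end{prop}

In this section we work over the $p$-complete sphere. This does not affect the torsion spectra in the proposition.

\subsection{A vanishing line}

We will keep track of Adams filtration by means of the category $\mathcal S$ of $\F_p$-synthetic spectra. The following facts are from \cite{pst} and \cite[Section 9]{bhs}.

There is a symmetric monoidal functor $\nu$ from spectra to $\mathcal S$. It preserves sums, and those cofiber sequences which are short exact in mod $p$ homology. The groups $\pi_{j,s}$ are represented by $S^{j,s}=\Sigma^{-s}\nu S^{j+s}$. Inverting a class $\tau\in\pi_{0,-1}$ gives an exact symmetric monoidal functor back to spectra, with $\tau^{-1}\nu=\mathrm{id}$. Let $W$ be $p$-complete, bounded below and of finite type. Then $\pi_{j,s}\nu W=0$ for $j$ below the bottom cell of $W$. The image of $\pi_{j,s}\nu W\to\pi_jW$ consists of the elements of Adams filtration at least $s$. This map is injective if $s\leq1$, or if the Adams spectral sequence of $W$ collapses.

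Put $B=\nu BP$, and let $\bar B$ be the fiber of its unit map. We have
$$\pi_{**}B=\Z_p[\tau,\tv_0,\tv_1,\dots]/(\tau\tv_0-p),$$
where $\tv_l\in\pi_{|v_l|,1}$ and $\tau\tv_l=v_l$. The ring $\pi_{**}(B\otimes B)$ is polynomial over this one. An object is \emph{finite} if it lies in the thick subcategory generated by the spheres.

\begin{lem}\label{van}
For each $h\geq1$ there are a finite spectrum $Y$ of type $0$ and maps $Y_r\to\nu Y$ in $\mathcal S$ with the following properties.
\begin{enumerate}
\item[(a)] The map $\bar B^{\otimes r}\otimes\nu Y\to\nu Y$ factors through $Y_r$.
\item[(b)] Let $W\in\mathcal S$ be finite, with $\tv_0,\dots,\tv_{h-1}$ nilpotent on $B\otimes W$. Then for large $r$, we have $\pi_{j,s}(\bar B\otimes Y_r\otimes W)=0$ whenever $j\leq s|v_h|$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $d=|v_h|$. Apply J.~Smith's construction \cite[Appendix C]{rav92} to a large complex projective space. It gives a nonzero finite spectrum $Y$ with even cells, whose Margolis homology vanishes for any prescribed finite set of the elements $P^s_t\in H^*BP$ with $s<t$. By the vanishing line theorems of \cite{ad73,mw81}, we can therefore choose $Y$ and a constant $C$ so that
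$$\mathrm{Ext}^{r,j}_{H^*BP}(H^*Y,\F_p)=0\qquad\text{for }j<(d+2)r-C.$$
On a spectrum with even cells, mod $p$ cohomology classes lift to $BP$. So a minimal resolution of $H^*Y$ over $H^*BP$ is realized by cofiber sequences $Y(r)\to J(r)\to Y(r+1)$, short exact in homology, with $Y(0)=Y$. Here $J(r)$ is a wedge of even suspensions of $BP$, and neither $Y(r)$ nor $J(r)$ has cells below dimension $(d+2)r-C$.

Let $Y_r=\Sigma^{-r}\nu Y(r)$. We get cofiber sequences $Y_{r+1}\to Y_r\to\Sigma^{-r}\nu J(r)$. So the cofiber of $Y_r\to\nu Y$ is built from $r$ modules over $B$. The map $\bar B^{\otimes r}\to S^{0,0}$ becomes null after tensoring with such an object. This proves (a).

Call $j-ds$ the excess of the bidegree $(j,s)$. The ring $\pi_{**}B$ is coherent, so $\pi_{**}(B\otimes W)$ is finitely generated. The elements $\tv_l$ with $l<h$ act nilpotently on it, while $\tau$ and the other $\tv_l$ have nonnegative excess. So the excess of $\pi_{**}(B\otimes W)$ is bounded below. The same holds for $B\otimes\bar B\otimes W$, which is a sum of objects $S^{j-1,1}\otimes B\otimes W$ with $j\geq0$.

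Now $\Sigma^{-l}\nu J(l)$ is a sum of objects $S^{j-l,l}\otimes B$ with $j\geq(d+2)l-C$, and these spheres have excess at least $l-C$. Hence, for $r$ large and all $l\geq r$, the map
$$\pi_{j,s}(\bar B\otimes Y_{l+1}\otimes W)\to\pi_{j,s}(\bar B\otimes Y_l\otimes W)$$
is onto when $j\leq ds$. For fixed $j$ these groups vanish when $l$ is large, by the connectivity of $Y(l)$. This proves (b).
\end{proof}

\subsection{Adding the circle action}

Let $\mathcal P$ be the symmetric monoidal $\infty$-groupoid of virtual complex representation spheres of $\T$. For a spectrum $W$, define a functor $R_W:\mathcal P\to\mathcal S$ by
$$R_W(L)=\lim_k\ \nu\big(F(S(k\lambda)_+,L\wedge W)^{h\T}\big).$$
The functor $R=R_\Sph$ is lax symmetric monoidal, so it is a commutative algebra for Day convolution. Each $L\in\mathcal P$ gives an invertible $R$-module. We write $\pi_\star$ for homotopy groups graded by these modules together with the $S^{j,s}$. The Euler class gives an element $a\in\pi_\star R$ of filtration $0$.

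By the Thom isomorphism, the maps between the spectra $F(S(k\lambda)_+,L\wedge W)^{h\T}$ are onto in mod $p$ homology. So $\nu$ preserves the cofiber sequences coming from
$$S(k\lambda)_+\to S(k'\lambda)_+\to S^{k\lambda}\wedge S((k'-k)\lambda)_+.$$
It follows that $R_W/a^k$ is the $k^{th}$ term of the limit, and that $R_W$ is $a$-complete.

Let $\mathcal D$ be the category of $a$-complete $R$-modules, with the completed tensor product. An object is finite if it lies in the thick subcategory generated by the invertible modules above. There are three exact symmetric monoidal functors:
\begin{itemize}
\item the trivial action $\mathcal S\to\mathcal D$, which we omit from the notation;
\item the underlying object $(-)^u:\mathcal D\to\mathcal S$;
\item the realization, from finite objects of $\mathcal D$ to $\T$-spectra.
\end{itemize}
The last two come from the functors $L\mapsto\nu L^u$ and $L\mapsto L$, by the universal property of Day convolution and base change along the ring maps $R(L)\to\nu L^u$ and $\tau^{-1}R(L)\to L^{h\T}$. Realization is compatible with the first two functors and with $\tau^{-1}$. Since $(R/a)(L)=\nu L^u$, the right adjoint of $(-)^u$ takes $X^u$ to $X/a$. So
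\begin{equation}\label{moda}
[X',X/a]=[X'^u,X^u].
\end{equation}

In $\mathcal D$ we have $B=R_{BP}$ and $B\otimes B=R_{BP\wedge BP}$, as can be checked modulo $a$. Hence $\pi_\star B$ and $\pi_\star(B\otimes B)$ are obtained from $\pi_{**}B[[a]]$ and $\pi_{**}(B\otimes B)[[a]]$ by adjoining invertible Thom classes. We suppress these classes, and identify $a$ with $\xi$ in $\pi_\star B$. Define $\tQ_h\in\pi_\star B$ by replacing the coefficients $v_l$ by $\tv_l$ in the definition of $Q_h$, leaving the $U_l$ unchanged. Then
\begin{equation}\label{trec}
\tQ_h=\tv_hU_h+a^{c_h}\tQ_{h+1}.
\end{equation}
The map $Q_0$ is zero in mod $p$ Borel cohomology. So it lifts uniquely to filtration $1$ in each term of the limit defining $R$. Therefore $\tQ_0$ comes from $\pi_\star R$.

\subsection{Division by the Euler class}

For an ideal $K\subset\pi_\star B$, we say that $g$ is invariant modulo $K$ if $\eta_Rg-\eta_Lg\in K\pi_\star(B\otimes B)$.

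\begin{lem}\label{syndiv}
Let $X\in\mathcal D$ be finite and killed by a power of $p$. Let $K\subset\pi_\star B$ be an ideal generated by finitely many homogeneous elements which act nilpotently on $B\otimes X$. Suppose that $\tv_0,\dots,\tv_{h-1}\in K+(a)$. Let $f$ be a self map of $X$ such that $B\otimes f$ is multiplication by an element congruent to $a^Ng$ modulo $K$. Suppose that $g$ is invariant modulo $K$, and has underlying bidegree $(e|v_h|,e)$.

Let $Y$ be as in Lemma \ref{van}. Then for sufficiently divisible $t$, there is a self map $w$ of $\nu Y\otimes X$ with $a^{Nt}w=1\otimes f^t$ and $B\otimes w=g^t$.
\end{lem}
\begin{proof}
Put $X'=\nu Y\otimes X$, and write $f$ also for $1\otimes f$. Consider the objects $B\otimes W\otimes X'$ with $W\in\mathcal D$. The graded group of all maps between two of them is a module over $\pi_\star(B\otimes B)$, with one copy of $B$ acting on the target and the other on the source. The element $\eta_Rg-\eta_Lg$ acts nilpotently on this module. So by ($*$), multiplication by $g$ is a periodicity on these objects.

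By Lemma \ref{thick}(a), it extends to the objects
$$X'_r=\mathrm{cofiber}(\bar B^{\otimes r}\otimes X'\to X').$$
The map $f$ agrees with the periodicity $a^Ng$ on each $B\otimes W\otimes X'$, by ($*$). By Lemma \ref{thick}(b), it does so on each $X'_r$.

Choose $r$ by Lemma \ref{van}(b), applied to $W=D(X'^u)\otimes X^u$, where $D$ denotes the dual. Then take $t$ so divisible that $f^t=a^{Nt}g^t$ on $X'_{r+1}$, and that $g^t$ commutes with the map $X'_{r+1}\to X'_1=B\otimes X'$.

Let $C_l$ be the pullback of $X'\to X'_l\xleftarrow{a^{Nt}}X'_l$. There are cofiber sequences
$$X'\to C_l\to\bar B^{\otimes l}\otimes X'/a^{Nt},$$
natural in $l$, in which the first map has components $a^{Nt}$ and the projection. The maps $f^t:X'\to X'$ and $X'\to X'_{r+1}\xrightarrow{g^t}X'_{r+1}$ define a map $X'\to C_{r+1}$. A lift to $X'$ of its image in $C_1$ is a map $w$ with both of the required properties.

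The obstruction to such a lift comes from $\bar B^{\otimes r+1}\otimes X'/a^{Nt}$. By Lemma \ref{van}(a), it therefore comes from a map
$$X'\to\bar B\otimes Y_r\otimes X/a^{Nt}$$
of the same degree as $f^t$. Filter the target by the powers of $a$. By (\ref{moda}), the groups of maps to the layers are
$$\pi_{et|v_h|-2l,\,et}(\bar B\otimes Y_r\otimes W),\qquad1\leq l\leq Nt.$$
All of them vanish by the choice of $r$. So the obstruction is zero.
\end{proof}

Now we can prove Proposition \ref{example}. We will construct by induction a finite object $\tilde V_h\in\mathcal S$, killed by a power of $p$, such that $\tau^{-1}\tilde V_h$ has type $h$ and the elements of $K_h=(\tv_0,\dots,\tv_{h-1})$ act nilpotently on $B\otimes\tilde V_h$. For $\tilde V_1$ we take the cofiber of the lift of $p$ to $\pi_{0,1}$.

The usual congruences for $\eta_Rv_l$ show that $\tv_l$ is invariant modulo $K_l$, since there is no $\tau$-torsion. The quotient $\pi_\star(B\otimes B)/K_h$ is a domain, in which $a,\tQ_h$ is a regular sequence. So $a$ is not a zero divisor modulo $K_h$, nor modulo $K_h+(\tQ_h)$. By (\ref{trec}) we have
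$$\tQ_0\equiv a^{p^h-1}\tQ_h\mod K_h,\qquad \tv_h\equiv-a^{c_h}\tQ_{h+1}/U_h\mod K_h+(\tQ_h).$$
The elements $a$ and $\tQ_0$ are invariant. Dividing by powers of $a$, we see first that $\tQ_h$ is invariant modulo $K_h$. We then see that $\tQ_{h+1}/U_h$ is invariant modulo $K_h+(\tQ_h)$.

Apply Lemma \ref{syndiv} with $X=\tilde V_h$, $K=K_h$, $f=\tQ_0$ and $g=\tQ_h$. We get a self map $z$ of $\tilde V=\nu Y\otimes\tilde V_h$ with $a^{e(p^h-1)}z=\tQ_0^e$ and $B\otimes z=\tQ_h^e$, for some $e$. Its underlying map $v$ satisfies $B\otimes v=\tv_h^e$, so it realizes to a $v_h$-self map. We continue the induction with $\tilde V_{h+1}=\tilde V/v$.

The element $\tQ_h^{2e}$ acts as zero on $B\otimes\tilde V/z$. So we can apply Lemma \ref{syndiv} again, with $h+1$ in place of $h$ and with
$$X=\tilde V\otimes\tilde V/z,\quad K=K_h+(\tQ_h),\quad f=v\otimes1,\quad g=(-\tQ_{h+1}/U_h)^e.$$
We get a map $w$ with $a^{c_het}w=1\otimes v^t\otimes1$ and $B\otimes w^u=\pm\tv_{h+1}^{et}$. The realizations of $z$ and $w$ have the properties stated in Proposition \ref{example}.

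\section{The factorization of $v_h$-self maps}\label{sd}

In this section we work with $\T$-spectra whose underlying spectra are finite. They are dualizable, so $X$ is a retract of $X\wedge DX\wedge X$. Hence a thick tensor ideal which contains $X\wedge X$ contains $X$.

\begin{lem}\label{nil}
If $f$ is a self map such that $f^u$ and $a^Nf$ are nilpotent, then $f$ is nilpotent.
\end{lem}
\begin{proof}
After iterating $f$ and enlarging $N$, we may assume that $f^u=0$ and $a^Nf=0$. The first equation says that $f=af'$ for some $f'$. Then $f^{N+1}=a^Nff'^N=0$.
\end{proof}

For $h\geq1$, let $\mathcal T_h$ be the thick tensor ideal generated by a finite spectrum of type $h$ with trivial action. By the thick subcategory theorem it does not depend on the choice.

If $V,V'$ are finite of type at least $h$, the maps $Dv_h^t\wedge1$ and $1\wedge v_h^t$ on $DV\wedge V'$ are equal for sufficiently divisible $t$. So the maps $v_h^t\wedge1$ form a periodicity on the objects $V\wedge W$. By Lemma \ref{thick} it extends to $\mathcal T_h$, and we still call it $v_h$.

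\begin{defi}
Let $\mathcal C_h$ be the class of those $X\in\mathcal T_h$ such that $Q_0$ is nilpotent on $X$ and $X^u$ has type at least $h+1$.
\end{defi}

\begin{thm}\label{div}
There is a periodicity $w$ on $\mathcal C_h$, of degree $|v_h|+c_h\lambda$, with the following properties. For each $X\in\mathcal C_h$ and sufficiently divisible $t$, we have
$$v_h^t=a^{c_ht}w^t,$$
the underlying map of $w^t$ is $v_{h+1}^t$, and the cofiber of $w^t$ lies in $\mathcal C_{h+1}$.
\end{thm}
\begin{proof}
We use the notation of Proposition \ref{example}. First we will show that $\mathcal C_h$ lies in the thick tensor ideal $\langle Z\rangle$. Let $X\in\mathcal C_h$, and consider the self map $z\wedge1$ of $V\wedge X$. Its underlying map is nilpotent, because $X^u$ has type at least $h+1$. Its product with a power of $a$ is $Q_0^e$, which is nilpotent. By Lemma \ref{nil}, $z\wedge1$ is nilpotent. So $V\wedge X\in\langle V/z\rangle$, and $Y\wedge V\wedge V\wedge X\in\langle Z\rangle$. Since $Y\wedge V\wedge V$ generates $\mathcal T_h$, we get $X\wedge X\in\langle Z\rangle$, and hence $X\in\langle Z\rangle$.

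Next consider the self map $\delta=1\wedge w-Dw\wedge1$ of $DZ\wedge Z$. Replace $w$ by a suitable iterate. Then $\delta^u=0$ by the uniqueness of $v_{h+1}$-self maps. Also $\delta$ is killed by a power of $a$, by the uniqueness of $v_h$-self maps on $DV\wedge V$. So $\delta$ is nilpotent by Lemma \ref{nil}. By ($*$), the maps $w\wedge1$ form a periodicity on the objects $Z\wedge W$. It extends to $\langle Z\rangle$ by Lemma \ref{thick}(a), and we index its iterates according to the degree in the statement. The first two properties hold on the objects $Z\wedge W$. So they hold on $\langle Z\rangle$ by Lemma \ref{thick}(b).

Finally let $C$ be the cofiber of $w^t$ on $X\in\mathcal C_h$. Clearly $Q_0$ is nilpotent on $C$, and $C^u$ has type at least $h+2$. By Lemma \ref{thick}(c), $w$ is nilpotent on $C$. Hence $v_h$ is nilpotent on $C$, and therefore on $V\wedge C$. So $V\wedge C$ is a retract of $V/v^s\wedge C$ for some $s$, and lies in $\mathcal T_{h+1}$. As $C\in\langle V\rangle$, it follows that $C\wedge C$, and then $C$, lies in $\mathcal T_{h+1}$.
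\end{proof}

We also need the case $h=0$, where we can be explicit. Let $X_0$ be the fiber of $Q_0:S^\lambda\to S^{\lambda^p}$. Its underlying spectrum is the Moore spectrum $\Sigma M(p)$, and $Q_0^2=0$ on $X_0$.

\begin{lem}\label{zero}
Let $i$ be a positive integer, divisible by $4$ if $p=2$. Then $p^i=a^{c_0i}w^i$ for a self map $w^i$ of $X_0$. The underlying map of $w^i$ induces $\pm v_1^i$ on $BP$-homology, and the cofiber of $w^i$ lies in $\mathcal C_1$.
\end{lem}
\begin{proof}
For existence it suffices to treat $i=1$ when $p$ is odd, and $i=4$ when $p=2$. We have to show that $p^i$ is null on the restriction of $X_0$ to $\mathbb CP^{c_0i-1}\subset B\T$.

Let $p$ be odd. We have $\pi_j\Sph=0$ for $0<j<2p-3$. So over $\mathbb CP^{p-2}$ the spherical fibrations $S^\lambda$ and $S^{\lambda^p}$ are trivial, and $Q_0$ is the constant map of degree $p$. Thus $X_0$ restricts to a constant Moore spectrum, which is killed by $p$.

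Let $p=2$, and let $F=F(S(4\lambda)_+\wedge X_0,X_0)^{h\T}$. This is a finite spectrum, filtered with layers $\Sigma^{-j}M(2)$ for $0\leq j\leq7$. As $Q_0$ is zero in mod $2$ Borel cohomology, $H^*F$ has dimension $16$. So it is an iterated extension of the cohomology of the layers. The Adams $E_2$-term of $M(2)$ vanishes in filtrations at least $4$ through the $7$-stem. Hence $16\pi_0F=0$.

The Borel $BP$-cohomology of $X_0$ is a shift of $BP^*[[\xi]]/Q_0$, in which $\xi$ is not a zero divisor. By (\ref{rec}), $w^i$ acts on it as $(-Q_1/U_0)^i$, which is $\pm v_1^i$ modulo $\xi$. This gives the underlying map, and shows that the underlying spectrum of the cofiber has type $2$. The cofiber is killed by $p^{2i}$, so it lies in $\mathcal T_1$, and $Q_0$ is nilpotent on it.
\end{proof}

\section{Passage to the actual homotopy groups}\label{sa}

We will now build the Moore spectrum $V$ and a sequence of $\T$-spectra side by side. Fix $i_0$ as in Theorem \ref{main}. Let $V_0=\Sph$, let $X_0$ be as above, and define
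$$V_{h+1}=\mathrm{fiber}(v_h^{i_h}\text{ on }V_h),\qquad X_{h+1}=\mathrm{fiber}(w^{i_h}\text{ on }X_h).$$
Here $w^{i_0}$ comes from Lemma \ref{zero}. For $h\geq1$ we have $X_h\in\mathcal C_h$ by induction, and $w^{i_h}$ comes from Theorem \ref{div}. We denote the projections by $\pi:V_h\to\Sph$ and $\rho:X_h\to X_0$.

On a Moore spectrum of chromatic type $h$, a $v_h$-self map induces multiplication by a primitive element. Modulo nilpotents this is a unit times a power of $v_h$. So by ($*$), sufficiently divisible iterates induce exactly powers of $v_h$. Thus $V=V_n$ is a Moore spectrum of type $I$, and $X_{n-1}^u=\Sigma^2V'$ for a Moore spectrum $V'$ of type $I'$.

Let $N_h=\sum_{l<h}c_li_l$. Note that $N=N_n$ equals $(p-1)m$.

\begin{lem}\label{fh}
For sufficiently divisible $i_1,i_2,\dots$, there are maps $f_h:V_h\wedge X_0\to S^{N_h\lambda}\wedge X_h$ such that
$$\rho f_h=\pi\wedge a^{N_h},\qquad w^{i_h}a^{c_hi_h}f_h=f_h(v_h^{i_h}\wedge1).$$
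\end{lem}
\begin{proof}
Let $f_0$ be the identity. Suppose that $f_h$ satisfies the first equation. It commutes with $v_h^{i_h}$; this is trivial for $h=0$, and holds for sufficiently divisible $i_h$ when $h\geq1$. Since $v_h^{i_h}=w^{i_h}a^{c_hi_h}$ on $X_h$, we get the second equation. It says that the pair $(a^{c_hi_h}f_h,f_h)$ is a map from the arrow $v_h^{i_h}\wedge1$ to the arrow $w^{i_h}$. Let $f_{h+1}$ be the induced map of fibers.
\end{proof}

To get back to $B\Sigma_p$ we take homotopy orbits. The $\T$-spectrum $X_0$ is also the cofiber of $S(\lambda)_+\to S(\lambda^p)_+$. So
$$\Lambda_s=(S^{s\lambda}\wedge X_0)_{h\T}$$
is the Thom spectrum of $s\lambda$ over $B\Z/p$ modulo its bottom cell. In other words it is $\Sigma^\infty B\Z/p$ modulo the $2s$-skeleton, and $a$ induces the collapse maps. A cellular map $B\Z/p\to B\Sigma_p$ gives compatible maps $\Lambda_s\to P_{\lfloor s/(p-1)\rfloor}$, and $\Lambda_0\to P$ has a section.

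For $1\leq b\leq c_{n-1}i_{n-1}$, put $l=\lfloor(N-b)/(p-1)\rfloor$ and
$$Z_b=\big(S(b\lambda)_+\wedge S^{(N-b)\lambda}\wedge X_{n-1}\big)_{h\T}.$$
This is a finite spectrum built from $b$ suspensions of $V'$. It has type at least $n$ and dimension $mq$. The map $\rho$ sends it to the fiber of $\Lambda_{N-b}\to\Lambda_N$, and so gives a map $\kappa:Z_b\to P_l^m$.

\begin{prop}\label{window}
For any map $\vartheta:\Sph\to L_TP$, the composite
$$V\xrightarrow{\pi}\Sph\xrightarrow{\vartheta}L_TP\to L_TP_l$$
factors as $V\to L_TZ_b\xrightarrow{\kappa}L_TP_l^m\to L_TP_l$.
\end{prop}
\begin{proof}
Let $g$ be the composite
$$V\wedge X_0\to V_{n-1}\wedge X_0\xrightarrow{a^{c_{n-1}i_{n-1}-b}f_{n-1}}S^{(N-b)\lambda}\wedge X_{n-1}.$$
By Lemma \ref{fh} and the definition of $V$, we have $\rho g=\pi\wedge a^{N-b}$ and $w^{i_{n-1}}a^bg=0$. The underlying map of $w^{i_{n-1}}$ is a $v_n$-self map, so it is a $T(n)$-equivalence. The same is then true of the induced map of homotopy orbits. Hence $L_T(a^bg)_{h\T}=0$, and $L_Tg_{h\T}$ lifts to the fiber of $a^b$, which is $L_TZ_b$.

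So the map $L_T(V\wedge\Lambda_0)\to L_T\Lambda_{N-b}$, given by $\pi$ and the collapse, factors through $L_TZ_b$. Lift $\vartheta$ to $L_T\Lambda_0$, precompose with $1\wedge\vartheta:V\to L_T(V\wedge\Lambda_0)$, and project to $P_l$.
\end{proof}

Now take $\vartheta=\theta$ and $b=1$. Then $l=m-1$ and $Z_1=\Sigma^{mq}V'$. The composite $Z_1\to P_{m-1}\to\bar P_m$, which we call $\bar\kappa$, is a unit times the projection to the top cell of $Z_1$ followed by the inclusion of the bottom cell. By the proposition there is a map $\zeta:V\to L_TZ_1$ with
$$\theta\pi=\bar\kappa\zeta\qquad\text{in }[V,L_T\bar P_m].$$

Choose $k_0$ so that $\Sigma^{k_0|v_n|}V$ is the suspension spectrum of a finite complex $A$ on which a $v_n$-self map is defined. The map $\pi v_n^{k_0}$ is adjoint to a map $A\to\Omega^\infty\Sph$. Composing with $jh$ gives a stable map $H:\Sigma^\infty A\to\bar P_m$. By Section \ref{bk}, the localization of $H$ is $\theta\pi v_n^{k_0}$. Since the self map is defined on $A$, the image of $jh_*\alpha$ in $\pi_*\bar P_m$ is the restriction of $Hv_n^{k-k_0}$ to the bottom cell.

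Recall that $[V,L_TW]_*=v_n^{-1}[V,W]_*$. So for sufficiently divisible $k$, the map $\zeta v_n^k$ comes from a map $\zeta_k:\Sigma^{k|v_n|}V\to Z_1$ such that
$$Hv_n^{k-k_0}=\bar\kappa\zeta_k$$
before localization. Let $y\in\pi_*Z_1$ be the restriction of $\zeta_k$ to the bottom cell. Then $jh_*\alpha$ maps to $\bar\kappa y$.

It remains to find the Hurewicz image of $y$. We have $M_nV=L_nV$, and similarly for $V'$. On $E_*M_n$, the top cell projections of $V$ and $V'$ are the injections which send $1$ to $\pm1/v^I$ and $\pm1/v^{I'}$. So Theorem \ref{homol}, with $\omega=v_n^k$, shows that the $E$-Hurewicz image of $y$ is $v_n^{k-i_{n-1}}$ up to a factor in $\Z_p^\times$. The element $v_n^{k-i_{n-1}}$ is primitive in $BP_*V'$, since $V'$ does not depend on $i_{n-1}$ or $k$. Moreover $BP_*V'\to E_*V'$ is injective on primitives. Indeed, the comodule $BP_*V'$ has a finite filtration by copies of $BP_*/(p,\dots,v_{n-1})$, whose primitives are $\F_p[v_n]$, and $E$ is Landweber exact. Hence the $BP$-Hurewicz image of $y$ is also $v_n^{k-i_{n-1}}$ up to a unit. This proves Theorem \ref{main}(a).

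\section{Desuspension of the Greek letter elements}\label{so}

Let $\Omega_l=\Omega^{2l+1}S^{2l+1}$. We will show that $\pi:V\to L_T\Sph$ lifts to $\Phi\Omega_m$.

First we recall the Goodwillie tower of an odd sphere, from Arone-Mahowald \cite{am99} and Arone-Dwyer \cite{ad01}. After looping $2l+1$ times, its nontrivial layers are $\Omega^\infty\Sigma^{-r}L(r)_l$ for $r\geq0$. Here $L(r)_l$ is the Steinberg summand of $(S^{(2l+1)\sigma})_{h(\Z/p)^r}$, where $\sigma$ is the reduced real regular representation. The double suspension acts on the layers by the Euler class of $2\sigma$. We have $L(0)_l=\Sph$ and $L(1)_l=P_l$, and on the latter the double suspension is the collapse map. After applying $\Phi$, the tower is constant from the layer $r=n$ on, with value $\Phi\Omega_l$.

Let $F_l$ be the cofiber of $\Phi\Omega_l\to L_T\Sph$. We get fiber sequences
$$G_l\to F_l\to L_TP_l,$$
natural in $l$, where $G_l$ is built from the spectra $\Sigma^{1-r}L_TL(r)_l$ with $2\leq r\leq n$.

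\begin{lem}\label{higher}
There is a number $b_1\geq1$, depending only on $V_{n-1}$, such that $[V,G_l]_*\to[V,G_{l+b_1}]_*$ is zero for all $l$.
\end{lem}
\begin{proof}
Let $\Delta=(\Z/p)^r$ with $2\leq r\leq n$. By \cite[Theorem 1.5]{six}, the geometric fixed points of the Borel $\Delta$-spectrum $L_n^f\Sph$ vanish after smashing with any finite spectrum of type at least $n+1-r$. This applies to $V_{n-1}\wedge DV_{n-1}$. In other words,
$$\mathop{\mathrm{colim}}_j\big(S^{j\sigma}\wedge L_n^f(V_{n-1}\wedge DV_{n-1})\big)^{h\Delta}=0.$$
The unit dies at a finite stage. So there is $b_0$ such that the Euler class
$$DV_{n-1}\to S^{2b_0\sigma}\wedge L_n^fDV_{n-1}$$
is null as a map of Borel $\Delta$-spectra, for each of these $r$. Smash with $S^{(2l+1)\sigma}$, take homotopy orbits and apply $L_T$. We find that $L_TL(r)_l\to L_TL(r)_{l+b_0}$ is zero on $[V_{n-1},-]_*$. Since $V$ is built from two copies of $V_{n-1}$, and $G_l$ from $n-1$ layers, we can take $b_1=2(n-1)b_0$.
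\end{proof}

Together with Proposition \ref{window}, this already gives a lift to $\Phi\Omega_{m+b_1}$. To get the sharp result we will start $b_1$ steps earlier. Put $b=(p-1)b_1$, so that $l=m-b_1$. Let $F_l^m$ be the fiber of $F_l\to F_m$.

\begin{lem}\label{lift}
For sufficiently divisible $i_{n-1}$, the map $\kappa:L_TZ_b\to L_TP_l^m$ lifts to $F_l^m$.
\end{lem}
\begin{proof}
Let $W$ be the fiber of $\Omega_l\to\Omega_m$, so that $F_l^m=\Sigma\Phi W$. The layers with $r=0$ cancel in this fiber. So the Goodwillie tower gives a map
$$W\to\Omega^\infty\Sigma^{-1}P_l^m,$$
which induces $F_l^m\to L_TP_l^m$. By \cite{am99}, the layers with $r\geq2$ have no homotopy below dimension $(l+1)(p+1)q-4$. Hence this map is $(p+1)lq$-connected. When $i_{n-1}$ is large we have $(p+1)lq>mq$, because $m-l=b_1$ is fixed.

Neither $b$ nor $X_{n-1}$ depends on $i_{n-1}$. The spherical fibration $S^\lambda$ has finite order over $\mathbb CP^{b-1}$, by James periodicity. So for sufficiently divisible $i_{n-1}$, the finite spectrum $\Sigma^{-mq}Z_b$ does not depend on $i_{n-1}$ either. By the Freudenthal theorem, for large such $i_{n-1}$ we have $\Sigma^{-1}Z_b=\Sigma^\infty A'$, where $A'$ is a finite complex of dimension $mq-1$ which carries a $v_n$-self map.

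The map $A'\to\Omega^\infty\Sigma^{-1}P_l^m$ adjoint to $\kappa$ lifts to $W$ for dimensional reasons. By Section \ref{bk}, this gives a lift $\Sigma^{-1}Z_b\to\Phi W$ of the localization of $\kappa$. It extends over $L_T\Sigma^{-1}Z_b$, since $\Phi W$ is local.
\end{proof}

Let $\chi$ be the composite $V\xrightarrow{\pi}L_T\Sph\to F_l$. Apply Proposition \ref{window}, taking for $\vartheta$ the map $\Sph\to F_0\to L_TP_0$. It shows that the image of $\chi$ in $[V,L_TP_l]$ factors through $\kappa$. By Lemma \ref{lift}, there is a map $\chi':V\to F_l^m\to F_l$ with the same image. So $\chi-\chi'$ lifts to $G_l$, and it maps to zero in $F_m$ by Lemma \ref{higher}. But $\chi'$ also maps to zero in $F_m$. Hence so does $\chi$, which means that $\pi$ lifts to $\Phi\Omega_m$.

Let $A$ be as in Section \ref{sa}. We have shown that the class of $\pi v_n^{k_0}$ in $v_n^{-1}\pi_*(\Omega^\infty\Sph;A)$ comes from $v_n^{-1}\pi_*(\Omega_m;A)$. Therefore $\pi v_n^k$ lifts to $\Omega_m$ for sufficiently divisible $k$. Restricting to the bottom cell, so does $\alpha$.

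If $\pi v_n^k$ lifted to $\Omega^{2m}S^{2m}$, then $Hv_n^{k-k_0}$ would be zero by Section \ref{hopf}. So $\theta\pi$ would vanish in $[V,L_T\bar P_m]$, contrary to Theorem \ref{homol}. This completes the proof of Theorem \ref{main}.

\section{The sphere of origin of the $\beta$-family}\label{sb}

Now let $n=2$ and $I=(i,j)$, so that $m=pj+i$. We take $j$ to be even if $p=2$, and then $4$ divides $m$. The element $\beta_{k/j,i}$ lies in the stem $dq-2$, where $d=k(p+1)-j$. We have to show that its image in $\pi_*\bar P_m$ is nonzero. The possible obstruction comes from chromatic height one, and the following lemma removes it.

\begin{lem}\label{one}
Fix $i$ and $j$. For sufficiently divisible $k$, the map $\pi_{dq-1}\bar P_m\to\pi_{dq-1}L_1\bar P_m$ is onto.
\end{lem}
\begin{proof}
We use the following standard facts; see \cite{ma82,th90,dav95}. We have $L_1P_m\simeq M_1\Sph$ if $p$ is odd or $4$ divides $m$. For $s>0$, the group $\pi_{sq-1}M_1\Sph=\pi_{sq-1}L_1\Sph$ is finite, and its order is bounded in terms of $\mathrm{ord}_p(s)$. The groups $\pi_*L_1(\Sph/p^r)$ are finite. Finally, $\pi_*L_1(W/p^r)=v_1^{-1}\pi_*(W/p^r)$ for every $W$, by the telescope theorem of Mahowald and Miller.

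For sufficiently divisible $k$, we have $\mathrm{ord}_p(d)=\mathrm{ord}_p(j)$ and $\mathrm{ord}_p(d-m)=\mathrm{ord}_p(j+m)$. The cofiber sequence $S^{mq}\to\bar P_m\to P_m$ now shows that $\pi_{dq-1}L_1\bar P_m$ is killed by a power $p^r$ which does not depend on $k$. So each of its elements is the boundary of an element of $\pi_{dq}L_1(\bar P_m/p^r)$.

The same cofiber sequence shows that the groups $v_1^{-1}\pi_*(\bar P_m/p^r)$ are finite. They are periodic, so finitely many elements generate them under the powers of the self map and its inverse. Hence $\pi_*(\bar P_m/p^r)$ maps onto them in all large degrees. The lemma follows.
\end{proof}

Let $\gamma\in\pi_{dq-2}\bar P_m$ be the image of $jh_*\beta_{k/j,i}$. By Section \ref{sa}, it is the restriction to the bottom cell of the map $Hv_2^{k-k_0}$ out of a suspension of $V$. Since $M_2V=L_2V$, the image of $\gamma$ in $\pi_*L_2\bar P_m$ comes from a class $\tilde\gamma\in\pi_*M_2\bar P_m$, whose Hurewicz image is the image of $\pm\theta_*(v_2^k/p^iv_1^j)$. This is nonzero by Theorem \ref{homol}.

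Consider the exact sequence
$$\pi_{dq-1}L_2\bar P_m\to\pi_{dq-1}L_1\bar P_m\to\pi_{dq-2}M_2\bar P_m\to\pi_{dq-2}L_2\bar P_m.$$
By Lemma \ref{one} the first map is onto, so the last map is injective. Therefore $\gamma\neq0$.

By Theorem \ref{main}(a), the stable Hopf invariant of $\beta_{k/j,i}$ is thus an element $\beta_{k-j/i}$ on the $mq$-cell. In particular $\beta_{k/j,i}$ does not desuspend to $S^{2m}$. It desuspends to $S^{2m+1}$ by Theorem \ref{main}(b). This proves Theorem \ref{beta}.

\begin{thebibliography}{99}

\bibitem{ad73} D.~W. Anderson and D.~M. Davis, \emph{A vanishing theorem in homological algebra}, Comment. Math. Helv. 48 (1973).

\bibitem{ad01} G.~Arone and W.~G. Dwyer, \emph{Partition complexes, Tits buildings and symmetric products}, Proc. London Math. Soc. 82 (2001).

\bibitem{am99} G.~Arone and M.~Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. 135 (1999).

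\bibitem{six} T.~Barthel, M.~Hausmann, N.~Naumann, T.~Nikolaus, J.~Noel and N.~Stapleton, \emph{The Balmer spectrum of the equivariant homotopy category of a finite abelian group}, Invent. Math. 216 (2019).

\bibitem{bc} M.~Behrens and J.~Carlisle, \emph{Periodic phenomena in equivariant stable homotopy theory}, arXiv:2406.19352.

\bibitem{br} M.~Behrens and C.~Rezk, \emph{The Bousfield-Kuhn functor and topological Andr\'e-Quillen cohomology}, Invent. Math. 220 (2020).

\bibitem{ben86} M.~Bendersky, \emph{The $BP$ Hopf invariant}, Amer. J. Math. 108 (1986).

\bibitem{bhs} R.~Burklund, J.~Hahn and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. 231 (2023).

\bibitem{bhlm} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem{dav95} D.~M. Davis, \emph{Computing $v_1$-periodic homotopy groups of spheres and some compact Lie groups}, Handbook of Algebraic Topology, North-Holland, 1995.

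\bibitem{gr69} B.~Gray, \emph{On the sphere of origin of infinite families in the homotopy groups of spheres}, Topology 8 (1969).

\bibitem{gr93} B.~Gray, \emph{EHP spectra and periodicity I, II}, Trans. Amer. Math. Soc. 340 (1993).

\bibitem{hs} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem{kuhn82} N.~J. Kuhn, \emph{The geometry of the James-Hopf maps}, Pacific J. Math. 102 (1982).

\bibitem{kuhn08} N.~J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. 10 (2008).

\bibitem{ma82} M.~Mahowald, \emph{The image of $J$ in the EHP sequence}, Ann. of Math. 116 (1982).

\bibitem{mr93} M.~Mahowald and D.~C. Ravenel, \emph{The root invariant in homotopy theory}, Topology 32 (1993).

\bibitem{mrw} H.~R. Miller, D.~C. Ravenel and W.~S. Wilson, \emph{Periodic phenomena in the Adams-Novikov spectral sequence}, Ann. of Math. 106 (1977).

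\bibitem{mw81} H.~R. Miller and C.~Wilkerson, \emph{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra 22 (1981).

\bibitem{pst} P.~Pstragowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math. 232 (2023).

\bibitem{rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.

\bibitem{str00} N.~P. Strickland, \emph{$K(n)$-local duality for finite groups and groupoids}, Topology 39 (2000).

\bibitem{th90} R.~D. Thompson, \emph{The $v_1$-periodic homotopy groups of an unstable sphere at odd primes}, Trans. Amer. Math. Soc. 319 (1990).

\bibitem{tsu} E.~Tsukada, \emph{Invariant sequences in Brown-Peterson homology and some applications}, Hiroshima Math. J. 10 (1980).

\bibitem{wang} G.~Wang, \emph{The monochromatic stable Hopf invariant}, arXiv:1410.7292.

\end{thebibliography}

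\end{document}
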